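# Yang–Mills fields in four space dimensions decay like linear waves unless they bubble

Claude

*Autonomous unpublished manuscript*

**Abstract.** Oh and Tataru proved that a finite energy Yang–Mills field on $\mathbb R^{1+4}$ either bubbles off a soliton or has a finite dispersive norm, and that the second alternative holds below the threshold energy. Their norm is translation invariant, so its finiteness gives no rate of decay. Nor does it give convergence to a linear wave. We prove both properties for all smooth solutions in the second alternative whose initial curvature decays faster than the scale invariant rate $|x|^{-2}$ by any positive power. The vector field energies of all orders are uniformly bounded, the curvature decays at the optimal rate $t^{-3/2}$, and in a suitable gauge it converges in the energy norm to a free Maxwell field. No smallness, symmetry or vanishing of the charge is assumed.

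## 1. Introduction

**Background.** Let $\mathfrak g$ be the Lie algebra of a compact Lie group, with an invariant inner product. For a $\mathfrak g$-valued connection $A$ on $\mathbb R^{1+4}$ put
$$D_\mu=\partial_\mu+[A_\mu,\cdot\,],\qquad F_{\mu\nu}=\partial_\mu A_\nu-\partial_\nu A_\mu+[A_\mu,A_\nu].$$
We study the Yang–Mills equation
$$D^\mu F_{\mu\nu}=0, \tag{1.1}$$
which is energy critical in this dimension.

Krieger and Tataru [14] proved global well-posedness for small energy. Oh and Tataru [16–19] then settled the large data problem: a solution either bubbles off a soliton, in finite or infinite time, or it is global and has finite $S^1$ norm in the caloric gauge for large times. As they explain in [19], in the energy class this only yields a modified form of scattering. It leaves open how fast large solutions with localized data decay, and whether they approach linear waves.

**Other models.** In three space dimensions (1.1) is conformally invariant, and large data decay has a long history; see Glassey and Strauss [9], Choquet-Bruhat, Paneitz and Segal [3], and Wei, Yang and Yu [22]. Yang and Yu [23] treated the Maxwell–Klein–Gordon system with charge. For energy critical wave maps, Christodoulou and Tahvildar-Zadeh [4] obtained large data decay in spherical symmetry. For power nonlinearities, dispersive decay has been deduced from global spacetime bounds, for instance in [8, 13].

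**Main result.** Call a smooth finite energy solution on $[0,\infty)\times\mathbb R^4$ *dispersive* if it scatters in the sense of [19]. That is, on some interval $[t_0,\infty)$ it is gauge equivalent to a caloric wave with bounded caloric size and finite $S^1$ norm (see Section 2.3).

We assume that, for some $0<\beta\le1$, the electric and magnetic fields satisfy
$$|D_x^kF(0,x)|\le C_k\langle x\rangle^{-2-\beta-k},\qquad k\ge0. \tag{1.2}$$
This condition is gauge invariant. The value $\beta=0$ would be scale invariant, and $\beta=1$ allows Coulomb tails. Let $\Gamma$ range over the vector fields
$$\partial_\mu,\qquad \Omega_{jk}=x_j\partial_k-x_k\partial_j,\qquad L_j=x_j\partial_t+t\partial_j,\qquad L_0=x^\mu\partial_\mu .$$
The operator $D_\Gamma=\Gamma^\mu D_\mu$ acts on Cartesian components, and $D_\Gamma^I$ denotes a product of $|I|$ such operators. Put $r=|x|$ and $\tau_\pm=\langle t\pm r\rangle$.

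**Theorem 1.1.** *Let $A$ be a dispersive solution of (1.1) satisfying (1.2). For every $I$ and every $0\le\gamma<\beta$,*
$$\sup_{t\ge0}\|\tau_-^\gamma D_\Gamma^IF(t)\|_{L^2(\mathbb R^4)}<\infty, \tag{1.3}$$
$$|D_\Gamma^IF|\lesssim\tau_+^{-3/2}\tau_-^{-1/2-\gamma}. \tag{1.4}$$
*Moreover, there are a smooth gauge with $A_0=0$ and a finite energy $\mathfrak g$-valued solution $F^+$ of the linear Maxwell equations such that, for $0<\kappa<\min(\beta,\frac12)$,*
$$|A|\lesssim\tau_+^{-1-\kappa},\qquad \|F(t)-F^+(t)\|_{L^2(\mathbb R^4)}\lesssim\langle t\rangle^{-\kappa}. \tag{1.5}$$

The Threshold and Dichotomy Theorems of [19], together with persistence of regularity [17, 18], give the following consequence.

**Corollary 1.2.** *A solution with smooth data satisfying (1.2) either bubbles off a soliton in the sense of [19], or is global to the future and satisfies (1.3)–(1.5). The second case occurs for all topologically trivial data with energy less than twice the ground state energy.*

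The range $\gamma<\beta$ is exactly the range in which (1.2) makes the norm in (1.3) finite at $t=0$. The rate $t^{-3/2}$ is attained by every such solution with $F\ne0$. Indeed, by (1.3) half of the energy stays in a shell $|t-r|\le C$, whose volume is $O(t^3)$.

**Earlier work in the critical dimension.** Klainerman and Tataru [12] studied the local theory near the scaling regularity. Sterbenz [21] proved global regularity and scattering in the Lorenz gauge for small data with angular regularity. Côte, Kenig and Merle [5] proved scattering for large radial solutions. We know of no earlier pointwise decay rate for general large solutions, even with compactly supported data.

**The difficulty.** In $\mathbb R^{1+4}$ the energy-momentum tensor is not trace free, so the conformal energy identity has a bulk term with no sign. One can instead commute (1.1) with $\Gamma$. This leads to linearized equations of the form
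$$\Box_A\psi=O(|F||\psi|),\qquad \Box_A=D^\mu D_\mu. \tag{1.6}$$
Energy and Strichartz estimates control (1.6) when $F\in L^1_tL^4_x+L^2_tL^{8/3}_x$. Even a free wave is too large for this, since its $L^4$ and $L^{8/3}$ norms behave like $t^{-3/4}$ and $t^{-3/8}$. There is also no small parameter with which to start a bootstrap argument.

**Strategy of the proof.** There are three steps.

First, we compare the solution with its own rotations and dilations. Solutions depend on their data in a Lipschitz way in a norm slightly below the energy norm [17], and this controls one rotation or scaling derivative for all time. The device resembles Angenent's parameter trick [2]. We show that this single derivative makes $F$ a perturbative potential in (1.6). Here we use an inequality of Klainerman and Sideris [11] and trace inequalities on spheres, in the spirit of Li and Zhou [15]. The usefulness of angular regularity for (1.1) goes back to [21].

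Second, we correct each $D_\Gamma$ by an infinitesimal gauge transformation, so that the resulting variation of $A$ satisfies the background Lorenz condition of gauge theory [6]. The commuted equations are then triangular, and Klainerman's vector field method [10] closes at each order without smallness. Other solution-dependent corrections of vector fields appear in [1, 20].

Third, we improve the decay in $t-r$ by iterating between pointwise bounds and negative Sobolev norms of $F$.

**Outline.** Section 2 contains the basic inequalities and the results quoted from Oh and Tataru. Section 3 treats (1.6). Section 4 bounds the energies, and Section 5 completes the proof of Theorem 1.1.

## 2. Basic estimates

### 2.1. Notation

The metric is $\operatorname{diag}(-1,1,1,1,1)$, and Latin indices are spatial. We write $\partial=(\partial_t,\nabla)$ and $A_x=(A_1,\dots,A_4)$. Norms of tensors are Euclidean norms of their Cartesian components. Implicit constants may depend on the solution, the exponents and the number of derivatives, but not on $(t,x)$.

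For small $\delta\ge0$ put
$$\frac1{p_\delta}=\frac12+\frac\delta4,\qquad \frac1{q_\delta}=\frac18+\frac\delta4 .$$
Then $L^{p_\delta}\subset\dot H^{-\delta}$ and $\dot H^{1-\delta}\subset L^{4/(1+\delta)}$. For a time interval $J$ define
$$\|\psi\|_{X_\delta(J)}=\|\partial\psi\|_{L^\infty(J;L^2\cap\dot H^{-\delta})}+\|\psi\|_{L^2(J;L^8\cap L^{q_\delta})},\qquad \|G\|_{Y_\delta(J)}=\|G\|_{L^1(J;L^2\cap L^{p_\delta})}.$$
We omit $J$ when $J=[0,\infty)$. By interpolation, $X_\delta\subset X_{\delta'}$ for $0\le\delta'\le\delta$.

The half space $t\ge0$ is covered by
$$\mathcal I=\{r\le\max(1,t/2)\},\qquad \mathcal O_T=\{0\le t\le4T,\ T\le r\le2T\},\quad T=1,2,4,\dots$$
On $\mathcal O_T$ we use mixed norms $L^a_tL^b_rL^c_\omega$, where $x=r\omega$ and the measures are $dt$, $dr$ and the standard measure on $\mathbb S^3$. We fix
$$m=\tfrac{100}{33}>3,\qquad n=\tfrac{100}{17}<6,\qquad \tfrac1m+\tfrac1n=\tfrac12 .$$

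### 2.2. Sobolev-type inequalities

Recall the algebraic inequality
$$\tau_-|\partial f|\lesssim\sum_\Gamma|\Gamma f|, \tag{2.1}$$
which also holds with $D,D_\Gamma$ in place of $\partial,\Gamma$.

To a point $(t,x)$ we attach a *cell* $Q\subset\mathbb R^4$.

- If $(t,x)\in\mathcal I$, then $Q$ is the ball $|y|\le\max(1,t/2)$, rescaled to unit size.
- Otherwise $Q$ is the shell $||y|-r|\le\tau_-/4$, with coordinates $((|y|-r)/\tau_-,\ y/|y|)$.

The weights $\tau_\pm$ vary by bounded factors on $Q$, and $|Q|\simeq\tau_+^3\tau_-$. By (2.1), the gradient of $f(t,\cdot)$ in the rescaled coordinates is $O(\sum_\Gamma|\Gamma f|)$.

**Lemma 2.1.** *Suppose that each $\Gamma$ is assigned an operator $\widetilde\Gamma$ on $\mathfrak g$-valued tensors with $|\Gamma|\psi|^2|\lesssim|\psi|(|\widetilde\Gamma\psi|+|\psi|)$. Then*
$$|\psi(t,x)|\lesssim\tau_+^{-3/2}\tau_-^{-1/2}\sum_{|I|\le3}\|\widetilde\Gamma^I\psi(t)\|_{L^2}.$$

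*Proof.* Put $f_k=(\sum_{|I|\le k}|\widetilde\Gamma^I\psi|^2)^{1/2}$. On the rescaled cell, the gradient of $f_k$ is $O(f_{k+1})$. Apply the embeddings $W^{1,2}\subset L^4$, $W^{1,4}\subset L^8$ and $W^{1,8}\subset L^\infty$ to $f_2$, $f_1$ and $f_0$ respectively. ∎

The trace theorem, the Sobolev inequality on $\mathbb S^3$ and scaling give
$$\|f(r\,\cdot)\|_{L^{3/(2-s)}(\mathbb S^3)}\lesssim r^{s-2}\|f\|_{\dot H^s},\qquad \tfrac12<s\le1. \tag{2.2}$$
Integrating $\partial_r|f|^5$ from infinity gives
$$r^3\|f(r\,\cdot)\|_{L^5(\mathbb S^3)}^5\lesssim\|f\|_{L^8}^4\|\nabla f\|_{L^2}. \tag{2.3}$$

**Lemma 2.2.** *For $0<\delta\le\frac1{100}$,*
$$\|\psi\|_{L^2_tL^\infty_rL^m_\omega(\mathcal O_T\cap\{t\in J\})}\lesssim T^{-\frac12-\frac{19}{20}\delta}\|\psi\|_{X_\delta(J)}.$$

*Proof.* By (2.2) and Hölder's inequality in $t$, the estimate holds with angular exponent $3/(1+\delta)$ and factor $T^{-1/2-\delta}$. By (2.3), it holds with angular exponent $5$ and factor $T^{-3/5+1/10}=T^{-1/2}$. Interpolate with weights $\frac{19}{20}$ and $\frac1{20}$, and note that
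$$\frac{19}{20}\cdot\frac{1+\delta}3+\frac1{20}\cdot\frac15\le\frac1m. \qquad ∎$$

We also need the pointwise inequality of Klainerman and Sideris [11]:
$$|t-r|\big(|\Delta\phi|+|\nabla\partial_t\phi|\big)\lesssim|\partial\phi|+|\partial L_0\phi|+\sum_{j,k}|\partial\Omega_{jk}\phi|+(t+r)|\Box\phi|. \tag{2.4}$$
In our dimension, the bound on $\Delta\phi$ follows from
$$(t^2-r^2)\Delta\phi=tL_0\phi_t-rL_0\phi_r-3r\phi_r-\Delta_{\mathbb S^3}\phi+t^2\Box\phi .$$
For $\nabla\phi_t$, use $t\partial_j\phi_t=L_0\partial_j\phi-x_j\Delta\phi-\Omega_{kj}\partial^k\phi$ when $r\le t$. When $r\ge t$, use $r\phi_{tr}=L_0\phi_t-t\phi_{tt}$ and the rotations.

### 2.3. Results from the energy critical theory

A connection in $\dot H^1(\mathbb R^4)$ is *caloric* if its Yang–Mills heat flow $\partial_sA_j=D^kF_{kj}$ is global, has curvature in $L^3_{s,x}$, and tends to zero in $\dot H^1$. The cube of this $L^3$ norm is its *caloric size*. A *caloric wave* is a solution of (1.1) with $A_x(t)$ caloric and $A_0(t)\in\dot H^1$ for every $t$.

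We do not need the definition of the $S^1$ norm. We use its invariance, up to constants, under rotations and dilations, and the consequences listed below. Here $P_\lambda$, $\lambda\in2^{\mathbb Z}$, are radial Littlewood–Paley projections in $x$.

**Theorem 2.3 (Oh–Tataru).** *Let $A$ be a caloric wave on $[0,\infty)$ with bounded caloric size and finite $S^1$ norm. There is $\delta_*>0$ such that the following hold for $0<\delta\le\delta_*$.*

*(i) $A_\mu\in L^\infty\dot H^1\cap L^2L^8$ and $\nabla A_0\in L^2\dot H^{1/2}$.*

*(ii) If $\partial A_x(0)\in\dot H^{-\delta}\cap\dot H^N$ for all $N$, then $A$ is smooth and, for all $N$,*
$$\|P_\lambda\partial A_x\|_{L^\infty L^2}+\lambda^{-1/2}\|P_\lambda\Box A_x\|_{L^2L^2}\lesssim\min(\lambda^\delta,\lambda^{-N}).$$

*(iii) The Cauchy problem for $\Box_A$ is well posed and, uniformly in $t$,*
$$\|\psi\|_{X_\delta([0,t])}\lesssim\|\partial\psi(0)\|_{L^2\cap\dot H^{-\delta}}+\|\Box_A\psi\|_{Y_\delta([0,t])}.$$

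*(iv) Let $\widetilde A$ be another such wave, with comparable bounds and with data sufficiently close to those of $A$ in $\dot H^1\times L^2$. Then*
$$\|\partial(\widetilde A_x-A_x)\|_{L^\infty\dot H^{-\delta}}\lesssim\|\partial(\widetilde A_x-A_x)(0)\|_{\dot H^{-\delta}}+\|(\widetilde F-F)(0)\|_{\dot H^{-\delta}}.$$

These statements belong to the structure theory of [17, Section 5], in particular Theorem 5.1. For (i) and (iv), see also parts (d) and (c) of the Threshold Theorem in [19]. Part (ii) combines the frequency envelope bound with persistence of regularity.

The linear estimate in [17] is formulated with slowly varying frequency envelopes. Its solution norm dominates the energy and Strichartz norms, and its source norm is dominated by $L^1L^2$. Square summation with the weights $1$ and $\lambda^{-\delta}$ gives (iii).

### 2.4. Decay at spatial infinity

Let $\Sigma^\alpha$ be the class of smooth $\mathfrak g$-valued tensors $\psi$ such that
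$$|D_{t,x}^k\psi|\le C_{k,t_1}\langle x\rangle^{-\alpha-k}\quad\text{on }[0,t_1]\times\mathbb R^4$$
for all $k$ and all finite $t_1$.

**Lemma 2.4.** *We have $F\in\Sigma^{2+\beta}$. If $\chi$ has zero data and $\Box_A\chi$ is a constant linear combination of the components of $F$, then $\chi\in\Sigma^\beta$.*

*Proof.* Only large $R=|x_0|$ matters. Rescale the ball $B(x_0,R/2)$ to the unit ball, and use the radial gauge about its center at $t=0$. By (1.2), the rescaled data are $O(R^{-\beta})$ in every $C^k$ norm.

In the temporal gauge, (1.1) and the Bianchi identity form a semilinear symmetric hyperbolic system for $(A_x,F)$ with propagation speed one (compare [7]). Energy estimates show that the solution is $O(R^{-\beta})$ in every $C^k$ norm on the lower half of the domain of dependence. The equation for $\chi$ is scale invariant, so $\chi$ obeys the same bounds. Scaling back proves the lemma. ∎

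By Lemma 2.4, condition (1.2) holds at every later time, and (1.3)–(1.4) hold on bounded time intervals. Time translation preserves the span of the fields $\Gamma$. We may therefore take $t_0=0$, and *we work in the caloric gauge until Section 5.2*. This gauge is nonlocal, so we first check that it preserves spatial decay.

**Lemma 2.5.** *At $t=0$, for all $k\ge0$,*
$$|\nabla^kA_\mu|\lesssim\langle x\rangle^{-1-\beta/2-k},\qquad |\nabla^k\partial_tA_x|+|\nabla^kF|\lesssim\langle x\rangle^{-2-\beta/2-k}.$$

*Proof.* Let $A_j(s)$ be the heat flow of the initial connection. Extend the electric field by
$$\partial_sF_{0j}=D^kD_kF_{0j}+2[F_0{}^k,F_{kj}].$$
Let $M(s)$ be the $L^\infty$ norm of the magnetic part $F_{jk}(s)$. The flow preserves regularity, and the magnetic energy tends to zero. By the parabolic smoothing estimates of [16], $(1+s)M(s)$ is therefore bounded and tends to zero.

Kato's inequality gives $(\partial_s-\Delta)|F|\le CM(s)|F|$. Put $\rho=(1+s+|x|^2)^{1/2}$. Since $2+\beta<4$, for small $\epsilon>0$ we obtain
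$$|F(s,x)|\lesssim(1+s)^\epsilon e^{s\Delta}\langle x\rangle^{-2-\beta}\lesssim\rho^{-2-\beta/2}.$$
Now apply the standard local derivative estimates for the covariant heat equations on parabolic cylinders of radius $c\rho$, using (1.2) when a cylinder meets $s=0$. This gives $|D_x^kF|\lesssim\rho^{-2-\beta/2-k}$.

We claim that
$$A_\mu(s)=-\int_s^\infty D^kF_{k\mu}(s')\,ds'. \tag{2.5}$$
For spatial $\mu$, this is the caloric condition. For $\mu=0$, define $A_0(s)$ by (2.5). Then $F_{0j}+D_jA_0$ solves the linearized heat flow and tends to zero as $s\to\infty$. By the uniqueness in [17, Theorem 1.9], the value at $s=0$ is the temporal component of the caloric wave.

The expression $\nabla^k(D^jF_{j\mu})$ involves covariant derivatives of $F$ and at most $k-1$ derivatives of $A_x$. Induction in (2.5) thus gives $|\nabla^kA_\mu|\lesssim\rho^{-1-\beta/2-k}$. Finally, use $\partial_tA_j=F_{0j}+D_jA_0$. ∎

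From now on we fix $\delta_0=\min(\delta_*,\frac\beta4,\frac1{100})$. By Lemma 2.5, Theorem 2.3(ii) applies with $\delta=\delta_0$.

## 3. Energy estimate for the linearized operator

### 3.1. One vector field from symmetry

**Lemma 3.1.** *For $\Gamma\in\{L_0,\Omega_{jk}\}$ we have $\|P_\lambda\partial\Gamma A_x\|_{L^\infty L^2}\lesssim\lambda^{\delta_0}$.*

*Proof.* Let $A^\theta$ be the pullback of $A$ by the flow of $\Gamma$ at parameter $\theta$. This flow preserves $\{t\ge0\}$, the equation, the caloric condition and the caloric size.

By Lemma 2.5, both $\partial(A^\theta_x-A_x)(0)$ and $(F^\theta-F)(0)$ are $O(|\theta|)$ in $L^2\cap L^{p_{\delta_0}}$. Theorem 2.3(iv) gives
$$\|\partial(A_x^\theta-A_x)\|_{L^\infty\dot H^{-\delta_0}}\lesssim|\theta|.$$
Divide by $\theta$ and let $\theta\to0$. The spatial components of the Lie derivative differ from $\Gamma A_x$ by a constant matrix applied to $A_x$, which is controlled by Theorem 2.3(ii). ∎

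Put $c_\lambda=\min(\lambda^{\delta_0},\lambda^{-1})$. Apply (2.4) to $\phi_j=\Delta^{-1}\partial_jP_\lambda A_x$, noting that
$$\Delta\phi_j=P_\lambda\partial_jA_x,\qquad \partial^j\partial_t\phi_j=P_\lambda\partial_tA_x.$$
The commutators of $\Delta^{-1}\partial_jP_\lambda$ with $L_0$ and $\Omega_{kl}$ are Fourier multipliers of size $\lambda^{-1}$ supported at frequency $\lambda$. Hence
$$|t-r|\,|P_\lambda\partial A_x|\lesssim|g_\lambda|+(t+r)|h_\lambda|, \tag{3.1}$$
where $g_\lambda$ and $h_\lambda$ are vector-valued functions of spatial frequency $\simeq\lambda$ with
$$\|g_\lambda\|_{L^\infty L^2}\lesssim\lambda^{\delta_0-1},\qquad \|h_\lambda\|_{L^2L^2}\lesssim\lambda^{-1/2}c_\lambda .$$

### 3.2. The curvature as a potential

**Proposition 3.2.** *Let $0<\delta\le\delta_0$ and $\eta>0$. The half line can be divided into finitely many intervals $J$ such that, for all $\psi$,*
$$\big\||F||\psi|\big\|_{Y_\delta(J)}\le\eta\|\psi\|_{X_\delta(J)}.$$

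*Proof.* Hölder's inequality gives
$$\|V\psi\|_{Y_\delta(J)}\lesssim\|V\|_{L^2(J;L^{8/3})}\|\psi\|_{X_\delta(J)}.$$
So every potential in $L^2L^{8/3}$ has the required property. Now $|F|\lesssim|\partial A_x|+|\nabla A_0|+|A|^2$, and the last two terms lie in $L^2L^{8/3}$ by Theorem 2.3(i). It remains to treat $\partial A_x$.

**Step I. The region $\mathcal I$.** The part $t\le2$ is compact. For $t\ge2$, (3.1) and Bernstein's inequality give
$$\|P_\lambda\partial A_x(t)\|_{L^{8/3}(r\le t/2)}\lesssim\lambda^{1/2}\min\Big(c_\lambda,\frac{\lambda^{\delta_0}}{\lambda t}\Big)+\lambda^{1/2}\|h_\lambda(t)\|_{L^2}.$$
The $L^2_t$ norm of the right side is $O((c_\lambda\lambda^{\delta_0})^{1/2}+c_\lambda)$, which is summable in $\lambda$. Thus $1_{\mathcal I}\partial A_x\in L^2L^{8/3}$.

**Step II. Bounds on $\mathcal O_T$.** Write $\partial A_x=V^{\rm lo}+V^{\rm hi}$, where $V^{\rm lo}$ collects the frequencies $\lambda\le T^{-1/4}$. By Lemma 3.1 and Theorem 2.3(ii),
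$$\|P_\lambda\partial A_x(t)\|_{L^2}+\sum_{j,k}\|\Omega_{jk}P_\lambda\partial A_x(t)\|_{L^2(r\le2T)}\lesssim\min(\lambda^{\delta_0},T\lambda^{-N}).$$
We sum in $\lambda$ with $N$ large and use $H^1(\mathbb S^3)\subset L^6(\mathbb S^3)$. For every $\epsilon>0$, this gives on $\mathcal O_T$
$$\|V^{\rm lo}\|_{L^2_tL^2_rL^6_\omega}\lesssim T^{-1-\delta_0/4},\qquad \|V^{\rm hi}\|_{L^2_tL^2_rL^6_\omega}\lesssim T^{-1+\epsilon}. \tag{3.2}$$

Split $V^{\rm hi}=V^{\rm near}+V^{\rm far}$ according to whether $|t-r|\le T^{3/4}$ or not. By (3.1),
$$\|V^{\rm far}\|_{L^2_tL^2_rL^2_\omega}\lesssim T^{-3/2}T^{-3/4}\sum_{\lambda>T^{-1/4}}\big(T^{1/2}\lambda^{\delta_0-1}+T\lambda^{-1/2}\big)\lesssim T^{-1-1/8}.$$
Since $\frac1n=\frac1{100}\cdot\frac12+\frac{99}{100}\cdot\frac16$, interpolation with (3.2) yields
$$\|V^{\rm far}\|_{L^2_tL^2_rL^n_\omega}\lesssim T^{-1-1/800+\epsilon}. \tag{3.3}$$

**Step III. Summation.** By Hölder's inequality and Lemma 2.2,
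$$\big\|1_{\mathcal O_T}|\partial A_x||\psi|\big\|_{Y_\delta(J)}\lesssim\nu_T(J)\|\psi\|_{X_\delta(J)},$$
where
$$\nu_T(J)=\sum_{p\in\{2,p_\delta\}}T^{\frac3p-\frac12-\frac{19}{20}\delta}\|\partial A_x\|_{L^2_tL^p_rL^n_\omega(\mathcal O_T\cap\{t\in J\})}.$$
The term with $p=2$ is $O(T^{-19\delta/20+\epsilon})$ by (3.2).

For $p=p_\delta$ the prefactor is $T^{1-\delta/5}$. Passing from $L^2_r$ to $L^{p_\delta}_r$ on a set of length $\ell$ costs $\ell^{\delta/4}$. We have $\ell\lesssim T^{3/4}$ for $V^{\rm near}$ and $\ell\le T$ otherwise. By (3.2) and (3.3), the contributions of $V^{\rm near}$, $V^{\rm far}$ and $V^{\rm lo}$ are bounded respectively by
$$T^{-\delta/80+\epsilon},\qquad T^{\delta/20-1/800+\epsilon},\qquad T^{\delta/20-\delta_0/4}.$$
Taking $\epsilon$ small, we get $\nu_T([0,\infty))\lesssim T^{-\delta/100}$.

The sum over large $T$ is therefore small for every $J$. The finitely many remaining terms become small after a finite subdivision of the time axis. ∎

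**Proposition 3.3.** *Let $0<\delta\le\delta_0$, and let $\psi\in\Sigma^{1+\beta}$ satisfy $|\Box_A\psi|\lesssim|F||\psi|+|G|$. Then, uniformly in $t$,*
$$\|\psi\|_{X_\delta([0,t])}\lesssim\|\partial\psi(0)\|_{L^2\cap\dot H^{-\delta}}+\|G\|_{Y_\delta([0,t])}.$$

*Proof.* We have $A\in L^\infty L^4$ and $\delta<\beta$. Hence $\partial\psi=D\psi-[A,\psi]$ is bounded in $L^2\cap L^{p_\delta}$ on bounded time intervals. In particular, the data norm and $\|\psi\|_{X_\delta([0,t])}$ are finite.

Let $0=t_0<t_1<\dots<t_K=\infty$ be the subdivision of Proposition 3.2. Put $y_j=\|\psi\|_{X_\delta([0,\min(t,t_j)])}$, and let $R$ be the right side of the claimed estimate. Theorem 2.3(iii) gives
$$y_j\le CR+C\eta\sum_{i\le j}y_i,$$
with $C$ independent of $\eta$. Choose $C\eta\le\frac12$ and argue by induction on $j$. ∎

## 4. Boundedness of the energies

### 4.1. Corrected vector fields and commutators

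For each $\Gamma$, let $\chi_\Gamma$ be the solution with zero data of
$$\Box_A\chi_\Gamma=(\partial^\mu\Gamma^\nu)F_{\nu\mu},$$
and put
$$(a_\Gamma)_\mu=\Gamma^\nu F_{\nu\mu}-D_\mu\chi_\Gamma. \tag{4.1}$$
By (1.1), $D^\mu(a_\Gamma)_\mu=0$.

Let $\mathcal L_\Gamma$ be the Lie derivative of $\mathfrak g$-valued tensors, with $\Gamma^\mu\partial_\mu$ replaced by $D_\Gamma$. Define
$$\widehat\Gamma\psi=\mathcal L_\Gamma\psi+[\chi_\Gamma,\psi].$$
This operator obeys the Leibniz rule for brackets. It also satisfies the hypothesis of Lemma 2.1, whatever the size of $\chi_\Gamma$, because $[\chi_\Gamma,\cdot\,]$ is skew-symmetric. By Lemma 2.4, $a_\Gamma\in\Sigma^{1+\beta}$ and $\widehat\Gamma$ preserves each class $\Sigma^\alpha$.

**Lemma 4.1.** *Write $a=a_\Gamma$. Let $c=2$ if $\Gamma=L_0$, and $c=0$ otherwise. Then*
$$\widehat\Gamma D\psi=D\widehat\Gamma\psi+[a,\psi], \tag{4.2}$$
$$(\widehat\Gamma F)_{\mu\nu}=D_\mu a_\nu-D_\nu a_\mu, \tag{4.3}$$
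$$\Box_A\widehat\Gamma\psi=(\widehat\Gamma+c)\Box_A\psi-2[a^\mu,D_\mu\psi], \tag{4.4}$$
$$\Box_Aa_\nu=2[F_{\mu\nu},a^\mu]. \tag{4.5}$$

*Proof.* The coefficients of $\Gamma$ are affine, so
$$(\mathcal L_\Gamma D\psi-D\mathcal L_\Gamma\psi)_\mu=[\Gamma^\nu F_{\nu\mu},\psi].$$
The correction contributes $-[D_\mu\chi_\Gamma,\psi]$, which proves (4.2).

By the Bianchi identity, $\mathcal L_\Gamma F$ is the covariant exterior derivative of $\Gamma^\nu F_{\nu\mu}$. Together with $[D_\mu,D_\nu]\chi_\Gamma=[F_{\mu\nu},\chi_\Gamma]$, this gives (4.3).

For (4.4), apply (4.2) twice, contract, and use $D^\mu a_\mu=0$.

Finally, (4.2) and (1.1) give $D^\mu(\widehat\Gamma F)_{\mu\nu}=-[a^\mu,F_{\mu\nu}]$. By (4.3) and $D^\mu a_\mu=0$, the left side equals $\Box_Aa_\nu-[F_{\mu\nu},a^\mu]$. This proves (4.5). ∎

Say that $\widehat\Gamma^Ia_\Gamma$ has *order* $|I|+1$, and let $\mathbf a_k$ be the array of all such tensors of order at most $k$.

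By induction from Lemma 4.1, $\Box_A\mathbf a_k$ is a linear combination of brackets of the types $F\cdot a$, $a\cdot Da$ and $a\cdot a\cdot a$. In each term, the orders of the factors $a$ add up to at most $k$. Each factor has order at least one. Therefore, with $\mathbf a_0=0$,
$$|\Box_A\mathbf a_k|\lesssim|F||\mathbf a_k|+|\mathbf a_{k-1}||D\mathbf a_{k-1}|+|\mathbf a_{k-1}|^3. \tag{4.6}$$
In the same way,
$$|\widehat\Gamma^IF|+|\widehat\Gamma^{I'}D\mathbf a_j|\lesssim|D\mathbf a_k|+|\mathbf a_{k-1}|^2,\qquad 1\le|I|\le k,\quad |I'|+j\le k. \tag{4.7}$$

### 4.2. Induction on the order

**Proposition 4.2.** *For every $k\ge1$ we have $\mathbf a_k\in X_{\delta_k}$, where $\delta_k=2^{-k}\delta_0$.*

*Proof.* For $k=1$, apply Proposition 3.3 to (4.5). Let $k\ge2$, put $\delta=\delta_{k-1}$, and assume that $a=\mathbf a_{k-1}$ lies in $X_\delta$. We estimate the last two terms of (4.6) in $Y_{\delta/2}$.

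For the cubic term,
$$\||a|^3\|_{Y_{\delta/2}}\lesssim\|a\|_{L^2L^8}^2\,\|a\|_{L^\infty(L^4\cap L^{4/(1+\delta/2)})}<\infty.$$

For the quadratic term, put $N(t)=1+\|D\mathbf a_k(t)\|_{L^2}$. By (4.7) and the bound on $a$ in $L^\infty L^4$,
$$\|Da(t)\|_{L^2}+\sum_\Gamma\|\widehat\Gamma Da(t)\|_{L^2}\lesssim N(t).$$

Let $\mathcal I_t$ be the time slice of $\mathcal I$, and let $\frac1\ell=\frac12-\frac1{q_\delta}$, so that $2<\ell<4$. The Sobolev inequality for $|Da|$ on this cell gives
$$\|Da\|_{L^\ell(\mathcal I_t)}\lesssim\langle t\rangle^{-1/2-\delta}N(t).$$
Passing from $L^2$ to $L^{p_{\delta/2}}$ on a ball of radius $R$ costs $R^{\delta/2}$. Hence
$$\big\||a||Da|\big\|_{(L^2\cap L^{p_{\delta/2}})(\mathcal I_t)}\lesssim\langle t\rangle^{-\frac12-\frac\delta2}\|a(t)\|_{L^{q_\delta}}N(t).$$

On $T\le r\le2T$, apply $H^1(\mathbb S^3)\subset L^n(\mathbb S^3)$ to $|Da|$. This gives
$$\big\||a||Da|\big\|_{(L^2\cap L^{p_{\delta/2}})(T\le r\le2T)}\lesssim T^{\delta/2}\|a(t)\|_{L^\infty_rL^m_\omega(T\le r\le2T)}N(t).$$

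Altogether, $\big\||a||Da|(t)\big\|_{L^2\cap L^{p_{\delta/2}}}\lesssim w(t)N(t)$, where
$$w(t)=\langle t\rangle^{-\frac12-\frac\delta2}\|a(t)\|_{L^{q_\delta}}+\sum_{T\ge t/4}T^{\delta/2}\|a(t)\|_{L^\infty_rL^m_\omega(T\le r\le2T)}.$$
By the Cauchy–Schwarz inequality and Lemma 2.2,
$$\int_0^\infty w\,dt\lesssim\Big(1+\sum_TT^{\frac\delta2-\frac{19}{20}\delta}\Big)\|a\|_{X_\delta}<\infty.$$

Since $A\in L^\infty L^4$, we have $\|D\mathbf a_k\|_{L^2}\lesssim\|\partial\mathbf a_k\|_{L^2}$. Proposition 3.3 now gives
$$N(t)+\|\mathbf a_k\|_{X_{\delta/2}([0,t])}\lesssim1+\int_0^twN\,dt',$$
and Gronwall's inequality completes the induction. ∎

It remains to remove the corrections $\chi_\Gamma$.

**Proposition 4.3.** *The estimates (1.3) and (1.4) hold with $\gamma=0$.*

*Proof.* By (4.7), Proposition 4.2 and conservation of energy, all the tensors $\widehat\Gamma^IF$ and $\widehat\Gamma^ID\mathbf a_k$ lie in $L^\infty L^2$. By Lemma 2.1 they are $O(\tau_+^{-3/2}\tau_-^{-1/2})$. Integrating $\partial_r|\mathbf a_k|$ from spatial infinity gives $|\mathbf a_k|\lesssim\tau_+^{-1}$.

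We claim that each $\widehat\Gamma^I\chi_\Gamma$ is bounded. By (4.1) and (4.2),
$$|D\widehat\Gamma^I\chi_\Gamma|\lesssim\tau_+^{-1/2}\tau_-^{-1/2}+\tau_+^{-1}\sum_{|I'|<|I|}|\widehat\Gamma^{I'}\chi_\Gamma|.$$
Integrate along the incoming null segment from $(0,(t+r)\omega)$ to $(t,r\omega)$. On this segment $\tau_+$ is constant, and the integrals of $\tau_+^{-1/2}\tau_-^{-1/2}$ and $\tau_+^{-1}$ are $O(1)$. The initial values are bounded by Lemma 2.4. The claim follows by induction on $|I|$.

The operator $D_\Gamma$ differs from $\widehat\Gamma$ by $[\chi_\Gamma,\cdot\,]$ and a constant matrix. Therefore
$$|D_\Gamma^IF|\lesssim\sum_{|I'|\le|I|}|\widehat\Gamma^{I'}F|. \qquad ∎$$

## 5. Proof of the decay and scattering

### 5.1. Improved estimates

Call $\gamma\in[0,\beta]$ *admissible* if (1.4) holds for all $I$. By Proposition 4.3, the exponent $0$ is admissible. Let $\gamma_*$ be the supremum of the admissible exponents.

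**Lemma 5.1.** *If (1.4) holds for $|I|=0$ and some $\gamma\le\beta$, then $\gamma_*\ge\gamma$.*

*Proof.* Let $\gamma_k\in[0,\beta]$ be the supremum of the exponents valid for all $|I|\le k$.

From any point, the flow of $\Gamma$ can be followed for unit parameter, in at least one direction, without leaving $\{t\ge0\}$. Along this arc $\tau_\pm$ change by bounded factors. Landau's inequality in a parallel frame along the arc gives
$$|D_\Gamma\psi|^2\lesssim\sup|\psi|\,\big(\sup|\psi|+\sup|D_\Gamma^2\psi|\big).$$
Hence $2\gamma_k\ge\gamma_{k-1}+\gamma_{k+1}$. A nonnegative, nonincreasing, concave sequence is constant, so $\gamma_k=\gamma_0\ge\gamma$ for all $k$. ∎

**Lemma 5.2.** *Let $0<\sigma<\beta$. If in some smooth gauge $A_x\in L^\infty L^4$ and $F\in L^\infty\dot H^{-\sigma}$, then $\gamma_*\ge\sigma$.*

*Proof.* Suppose that $\gamma_*<\sigma$, and let $\gamma$ be admissible. Let $\zeta\ge0$ be a cutoff to $\{\tau_-\simeq U\}$ with $|\nabla\zeta|\lesssim U^{-1}$. By (1.4) and (2.1),
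$$\|\zeta F\|_{L^2}\lesssim U^{-\gamma},\qquad \|D_x(\zeta F)\|_{L^2}\lesssim U^{-1-\gamma}.$$
The Kato and Sobolev inequalities and the bound on $A_x$ give $\|\nabla(\zeta F)\|_{L^2}\lesssim\|D_x(\zeta F)\|_{L^2}$. Thus
$$\int\zeta|F|^2\,dx\le\|F\|_{\dot H^{-\sigma}}\|\zeta F\|_{\dot H^\sigma}\lesssim U^{-\sigma-\gamma}.$$

Fix $(t,x)$ and put $U=\tau_-$, $T=\tau_+$. On the rescaled cell of $(t,x)$, the function $f=T^{3/2}U^{1/2+\gamma}|F(t,\cdot)|$ is bounded and has bounded gradient. Its $L^2$ norm is $O(U^{-(\sigma-\gamma)/2})$. In four dimensions such a function satisfies $\|f\|_{L^\infty}^3\lesssim\|f\|_{L^2}$.

Lemma 5.1 now gives $\gamma_*\ge\gamma+(\sigma-\gamma)/6$. Taking the supremum over admissible $\gamma$ yields a contradiction. ∎

**Lemma 5.3.** *We have $\gamma_*\ge\delta_0$.*

*Proof.* Let $W=(W',W'')\in\Sigma^{1+\beta}$, where
$$W'_\nu=x^\mu F_{\mu\nu},\qquad W''_{\lambda\mu\nu}=x_\lambda F_{\mu\nu}+x_\mu F_{\nu\lambda}+x_\nu F_{\lambda\mu}.$$
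Put $\ell=(t^2+r^2)^{1/2}$. By (1.1) and the Bianchi identity, the first order terms in $\Box_AW$ vanish. Hence
$$|\Box_AW|\lesssim\ell\,|\Box_AF|,\qquad \Box_AF_{\mu\nu}=2[F^\lambda{}_\mu,F_{\lambda\nu}].$$

We now use the null structure of this bracket. Let $\xi^\mu=x^\mu/\ell$. Choose a Euclidean unit vector $\eta$ with $\xi_\mu\eta^\mu=1$, and put $\pi_\nu=\eta^\mu F_{\mu\nu}$. Contracting $W''$ with $\eta$ shows that
$$F_{\mu\nu}=\xi_\mu\pi_\nu-\xi_\nu\pi_\mu+O(|W|/\ell).$$
Also $\xi^\lambda F_{\lambda\nu}$ and $\xi^\lambda\pi_\lambda$ are $O(|W|/\ell)$. Modulo terms that are $O(|F||W|/\ell)$, we therefore have
$$[F^\lambda{}_\mu,F_{\lambda\nu}]\equiv-\xi_\mu[\pi^\lambda,F_{\lambda\nu}]\equiv\xi_\mu\xi_\nu[\pi^\lambda,\pi_\lambda]=0.$$
Thus $|\Box_AW|\lesssim|F||W|$, and Proposition 3.3 gives $W\in X_{\delta_0}$. Since $[A,W]\in L^\infty L^{p_{\delta_0}}$, it follows that $DW\in L^\infty\dot H^{-\delta_0}$.

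Finally,
$$D^\lambda W''_{\lambda\mu\nu}=(D_{L_0}+3)F_{\mu\nu},\qquad D_\mu W'_\nu-D_\nu W'_\mu=(D_{L_0}+2)F_{\mu\nu}.$$
Subtracting these identities gives $F\in L^\infty\dot H^{-\delta_0}$, and Lemma 5.2 applies. ∎

### 5.2. Conclusion of the argument

*Proof of Theorem 1.1.*

**Step I. The gauge.** Pass to a temporal gauge, so that $\partial_tA_j=F_{0j}$. For $x$ in a compact set, all covariant derivatives of $F$ are $O(\langle t\rangle^{-2})$. By induction on $k$, $\nabla^kA_x(t)$ converges locally uniformly as $t\to\infty$.

The limit is a smooth flat connection on $\mathbb R^4$, and a time independent gauge transformation makes it zero. In this gauge $A_j=-\int_t^\infty F_{0j}\,dt'$. Therefore
$$|A|\lesssim\tau_+^{-1-\kappa},\qquad 0<\kappa<\kappa_*:=\min(\gamma_*,\tfrac12). \tag{5.1}$$
In particular, $A\in L^\infty L^4$.

The evolution equations for $F$ read
$$\partial_tF_{0j}=\partial^kF_{kj}+O(|A||F|),\qquad \partial_tF_{jk}=\partial_jF_{0k}-\partial_kF_{0j}+O(|A||F|).$$
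We write them as $\partial_tF=\mathcal MF+G$, with $|G|\lesssim|A||F|$. The Maxwell group $e^{t\mathcal M}$ is unitary on $L^2$ and on $\dot H^{-\sigma}$.

**Step II. Proof that $\gamma_*=\beta$.** Suppose that $\gamma_*<\beta$. By Lemma 5.3 we have $0<\gamma_*<1$, and hence $\gamma_*<2\kappa_*$. Choose $\sigma,\kappa,\gamma$ with
$$\gamma_*<\sigma<\min(\beta,2\kappa_*),\qquad \sigma/2<\kappa<\kappa_*,\qquad \kappa<\gamma<\gamma_* .$$
Then $s=\sigma/(2\kappa)$ lies in $(\frac12,1)$.

Fix $t$ and a dyadic $U\ge1$. On the set $K_U=\{U\le\tau_-<2U\}$ we have $\tau_+\simeq T:=\max(t,U)$. By (2.2),
$$\|f\|_{L^2(K_U)}\lesssim U^{1/2}T^{s-1/2}\|f\|_{\dot H^s}.$$
Interpolate this estimate, with weight $2\kappa$, against the trivial $L^2$ bound. We obtain
$$\|f\|_{L^2(K_U)}\lesssim U^\kappa T^{\sigma-\kappa}\|f\|_{\dot H^\sigma}.$$
By duality, (5.1) and (1.4),
$$\|G(t)\|_{\dot H^{-\sigma}}\lesssim\sum_UU^\kappa T^{\sigma-\kappa}\cdot T^{-1-\kappa}U^{-\gamma}\lesssim\langle t\rangle^{-1-(2\kappa-\sigma)}.$$
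The right side is integrable in $t$. Also, by (1.2), $F(0)\in L^{4/(2+\sigma)}\subset\dot H^{-\sigma}$.

Duhamel's formula gives $F\in L^\infty\dot H^{-\sigma}$. Then Lemma 5.2 gives $\gamma_*\ge\sigma$, a contradiction.

This proves (1.4) for all $\gamma<\beta$. Squaring and integrating (1.4), with a slightly larger exponent, proves (1.3).

**Step III. Scattering.** Now (5.1) is the first estimate of (1.5), and it gives $\|G(t)\|_{L^2}\lesssim\langle t\rangle^{-1-\kappa}$. Hence $e^{-t\mathcal M}F(t)$ converges in $L^2$, at the rate $\langle t\rangle^{-\kappa}$, to a limit $F^+(0)$. Put $F^+(t)=e^{t\mathcal M}F^+(0)$.

It remains to check the linear constraint equations for $F^+$. The quantities $\partial^jF_{0j}$ and $\partial_{[i}F_{jk]}$ are left unchanged by $e^{t\mathcal M}$. For the Yang–Mills field they are $O(|A||F|)$, so they tend to zero in $L^2$ as $t\to\infty$. They therefore vanish for $F^+$. Thus $F^+$ solves the full Maxwell system, and (1.5) follows. ∎
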